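# Polynomial bounds in the uniform dynamical Bogomolov theorem for split rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the uniform dynamical Bogomolov theorem for curves in $\mathbb P^1\times\mathbb P^1$ with constants polynomial in the degrees of the two maps and of the curve. In particular, two complex rational maps of degree at most $d$ either have the same preperiodic points or share at most $d^c$ of them, for an absolute constant $c$. The proof uses the arithmetic intersection of the curves $f^k(x)=f^k(y)$ with the diagonal, together with an isoperimetric argument that produces Euclidean orbifolds.

## 1. Introduction

Zhang's dynamical Bogomolov conjecture predicts that a subvariety has a dense set of small points only for a dynamical reason. For split maps and curves in $(\mathbb P^1)^2$ this is a theorem of Ghioca, Nguyen and Ye [GNY]. Mavraki and Schmidt [MS, Theorem 1.4] made it uniform along one-parameter families. Ji and Yap [JY], and DeMarco and Mavraki [DM], recently obtained bounds depending only on the degrees. In doing so they proved the conjecture of DeMarco, Krieger and Ye [DKY] on common preperiodic points, which Gong and Yap [GY] had settled for polynomials. The proofs in [JY, DM] use degenerations or bigness, and do not estimate how the bounds grow with the degrees.

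We show that the growth is polynomial. The main result is Theorem 1.3, which rests on Theorems 1.5 and 1.6. We start with an application.

**Theorem 1.1.** *There is an absolute constant $c$ such that any $f_1,f_2\in\mathbb C(z)$ with degrees in $[2,d]$ satisfy*
$$\mathrm{Prep}(f_1)=\mathrm{Prep}(f_2)\qquad\text{or}\qquad \#\big(\mathrm{Prep}(f_1)\cap\mathrm{Prep}(f_2)\big)\le d^{c}.$$

Interpolation shows that any such bound grows at least linearly in $d$; see [DH] for better examples. So the theorem is optimal apart from the value of $c$, which we do not determine.

### 1.1. Setup

The letters $c,c_0,c_1,\dots$ and all implied constants are absolute, and $c$ may change from line to line. For $\Phi=(f_1,f_2)$ put $\hat h_\Phi(x,y)=\hat h_{f_1}(x)+\hat h_{f_2}(y)$. Let $h(f)$ be the height of the coefficient vector of $f$, and $h_{\mathrm M}(f)$ its infimum over the conjugates of $f$.

Maps conjugate to power, $\pm$Chebyshev or Lattès maps are *exceptional*, and all others are *ordinary*. An exceptional map $f$ is a quotient of a self-map of a group $\mathbb G_f$, which is $\mathbb G_m$ or an elliptic curve.

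**Definition 1.2.** An irreducible curve $C\subset(\mathbb P^1)^2$ is *weakly special* if one of the following holds:

1. one of its projections is constant;
2. it is preperiodic under $(f_1^a,f_2^b)$ for some $a,b\ge1$;
3. both maps are exceptional and $C$ is the closure of the image of a coset in $\mathbb G_{f_1}\times\mathbb G_{f_2}$.

### 1.2. Polynomial uniformity in the dynamical Bogomolov conjecture

**Theorem 1.3.** *Let $f_1,f_2\in\overline{\mathbb Q}(z)$ have degrees in $[2,d]$. Let $C\subset(\mathbb P^1)^2$ be an irreducible curve over $\overline{\mathbb Q}$, of bidegree at most $(D,D)$, that is not weakly special. Then*
$$\#\Big\{z\in C(\overline{\mathbb Q}):\ \hat h_\Phi(z)\le \frac{1+h_{\mathrm M}(f_1)+h_{\mathrm M}(f_2)}{(dD)^{c}}\Big\}\le (dD)^{c}.$$

Thus in [MS, Theorem 1.4] one can take $M=\epsilon^{-1}=(dD)^c$, in every family and at every parameter where the fibre is not weakly special.

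**Corollary 1.4.** *If the maps and the curve are defined over $\mathbb C$ instead, then $C$ contains at most $(dD)^c$ preperiodic points of $\Phi$.*

### 1.3. A height gap and a height inequality

A *correspondence of degree $e$* is an irreducible curve $Y\subset(\mathbb P^1)^2$ of bidegree $(e,e)$. Its height with respect to $f$ is $\eta(Y)=(\pi_1^*\bar L\cdot\pi_2^*\bar L)/e$, where $\bar L$ is $\mathcal O(1)$ with the $f$-invariant adelic metric.

**Theorem 1.5.** *Let $f\in\overline{\mathbb Q}(z)$ be ordinary of degree $d$, and let $Y$ be a correspondence of degree $e$. Then $\eta(Y)=0$ or $\eta(Y)\ge (de)^{-c}(1+h_{\mathrm M}(f))$.*

The proof needs Ingram's comparison of moduli height and critical height [In] with polynomial constants. Let $h_{\rm crit}(f)$ be the sum of $\hat h_f$ over the critical points, with multiplicity.

**Theorem 1.6.** *If $f\in\overline{\mathbb Q}(z)$ is ordinary of degree $d$, then $h_{\mathrm M}(f)\le d^c(1+h_{\rm crit}(f))$.*

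### 1.4. A discussion of the proof

The curve $f^k(x)=f^k(y)$ has large arithmetic intersection with the diagonal. Either it meets the diagonal at critical points of positive height, or it is congruent to the diagonal at small primes. We show that a component of large genus inherits this property, and that conjugation by a correspondence of small height preserves it. Equidistribution allows only few curves of small height with this property. It follows that there are few correspondences of small height and genus at most one. This step replaces Levin's theorem on symmetries of Julia sets [Le].

If $\eta(Y)$ were positive but very small, the first few images of $Y$ under $(f,f)$ would therefore generate a finite equivalence relation. This relation comes from a Euclidean orbifold. The images have very different heights, and so they give three independent torsion points of the same prime order in a one-dimensional group, which is impossible.

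Several ideas are borrowed. Congruences were used for tori by Amoroso and David [AD]. The role of orbifolds in functional equations goes back to Ritt and Pakovich [Pa]. The count in Proposition 6.3 is modelled on Bellaïche's bound for finite invariant sets of correspondences [Be]. Section 4 draws on Zdunik's cohomological characterization of exceptional maps [Zd], and on the expansion of the hyperbolic metric off the postcritical set [Mc].

### 1.5. Structure of the paper

Section 2 collects background, and Section 3 contains the algebraic input. Theorem 1.6 is proved in Section 4. Section 5 studies intersections with the diagonal, and Section 6 proves Theorem 1.5. Theorem 1.3 follows in Section 7, and the statements over $\mathbb C$ in Section 8.

## 2. Preliminaries

### 2.1. Potentials

We use potential theory on the Berkovich line as in [BR]. Sums $\sum_v$ run over the places of a sufficiently large number field, with the usual weights. Put $\varepsilon_v=1$ if $v$ is archimedean or lies over a prime $p\le d$, and $\varepsilon_v=0$ otherwise. Then $\sum_v\varepsilon_v\le d$.

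Let $f$ have degree $d\ge2$. We conjugate $f$ so that $\infty$ is fixed and $0,1$ are preperiodic. For a homogeneous lift $F$ and a large constant $c_0$ put
$$H_v=c_0\Big(\log\frac{|F|_v^{2d}}{|\mathrm{Res}\,F|_v}+c_0d^2\varepsilon_v\Big),\qquad H=\sum_vH_v .$$
Then $1+h(f)\le H\ll d\,h(f)+d^3$. We prove Theorems 1.5 and 1.6 with $H$ in place of $1+h_{\mathrm M}(f)$.

At a place $v$, let $\mu$ be the equilibrium measure and $e^{-\lambda}$ the chordal distance. Let $G(x,y)=\lambda(x,y)+u(x)+u(y)$ be the dynamical Green function. For $\hat h=\hat h_f$ we have
$$|G-\lambda|\le H_v,\quad \int G(x,\cdot)\,d\mu=0,\quad G(fx,y)=\sum_{f(y')=y}G(x,y'),\quad \sum_vG_v(x,y)=\hat h(x)+\hat h(y).\tag{2.1}$$

Up to a constant, $u=\sum_j d^{-j-1}\log(\|F\|/\|\cdot\|^d)\circ f^j$. The map $f$ is $e^{H_v}$-Lipschitz. The function $\log(\|F\|/\|\cdot\|^d)$ is $e^{H_v}$-Lipschitz if $v\mid\infty$, and constant on discs of radius $e^{-H_v}$ otherwise. Cutting the series at $j=t/3$ gives the first estimate below, and Jensen's formula then gives the second:
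$$|u(x)-u(y)|\ll2^{-t/3}H_v\ \text{ if }\lambda(x,y)\ge tH_v,\qquad \int(\lambda(\cdot,a)-tH_v)^+d\mu\ll2^{-t/3}H_v.\tag{2.2}$$

Write $U_\sigma=\int G(\cdot,y)\,d\sigma(y)$. For $\sigma$ of total mass zero, $\|\sigma\|=\|\nabla U_\sigma\|$ is the energy norm. Let $\|\cdot\|_1$ be the norm of $L^1(\mu)$, and $\mathcal L\varphi(x)$ the mean of $\varphi$ over $f^{-1}(x)$. Then $U_\sigma\circ f=U_{f^*\sigma}$ and $\mathcal LU_\sigma=U_{f_*\sigma}/d$. Moreover
$$\|\mathcal L^kU_\sigma\|_1\le2d^{-k}H_v\,\mathrm{mass}|\sigma|,\qquad \Big\|\mathcal L^k\varphi-\int\varphi\, d\mu\Big\|_1\ll(d^{-k}H_v)^{1/2}\|\nabla\varphi\|.\tag{2.3}$$
The first bound holds because $\|G(\cdot,y)\|_1\le2H_v$. For the second, take a bounded function $\psi$ of mean zero and pair $\varphi$ with $d^{-k}f^{k*}(\psi\mu)$, whose energy norm is $\ll(d^{-k}H_v)^{1/2}\sup|\psi|$.

The next lemma uses the regularization method of Favre and Rivera-Letelier [FR1].

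**Lemma 2.1.** *Let $\sigma_v$ be probability measures satisfying one of the following conditions:*

* *$\sum_v\|\sigma_v-\mu_v\|^2\le\delta H$;*
* *each $\sigma_v$ is the uniform measure on the same set of at least $1/\delta$ algebraic points, of mean height at most $\delta H$.*

*Then $\sum_v\sup(-U_{\sigma_v})\ll\delta^{1/3}H$.*

*Proof.* We may assume $\delta\le1$. Let $t=c\log(2/\delta)$, and let $\sigma_a$ be the uniform measure on the circle $\lambda(\cdot,a)=tH_v$. At finite places this is a Dirac mass. By (2.2), $G(a,\cdot)\ge U_{\sigma_a}-O(\delta H_v)$ and $\|\sigma_a-\mu\|^2\ll tH_v$. Hence
$$-U_\sigma(a)\ll(tH_v)^{1/2}\|\sigma-\mu\|+\delta H_v,$$
and Cauchy–Schwarz settles the first case.

In the second case replace each point $a$ by $\sigma_a$. By (2.1) the resulting measures satisfy $\sum_v\|\sigma_v-\mu_v\|^2\ll t\delta H$, so the same estimate applies. ∎

### 2.2. Correspondences

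Let $\Omega$ be an algebraic closure of $\overline{\mathbb Q}(x)$. Two nonconstant elements $u,w\in\Omega$ of equal degree on a common curve $X$ form a generic point of a correspondence. We write $\eta(u,w)$ for its height.

Since $\bar L^2=0$, we have $2\eta(u,w)\deg u=-(u^*\bar L-w^*\bar L)^2$. By the arithmetic Hodge index theorem [YZ], $\ell=\sqrt\eta$ satisfies the triangle inequality, and
$$\sum_v\|u^*\mu_v-w^*\mu_v\|^2\le2\eta(u,w)\deg u .$$
In particular, for $Y$ of degree $e$,
$$\sigma_Y:=\pi_{2*}\pi_1^*\mu/e\quad\text{satisfies}\quad\sum_v\|\sigma_Y-\mu\|^2\le2\eta(Y).\tag{2.4}$$
In Sections 2–6 we put $\Phi=(f,f)$, so that $\eta(\Phi Y)=d\,\eta(Y)$. The diagonal is denoted by $\Delta$.

If $Y$ has geometric genus $\mathfrak g$, its *branching* is
$$b(Y)=\frac{\deg\mathrm{Ram}\,\pi_1+\deg\mathrm{Ram}\,\pi_2}{e}=4+\frac{4\mathfrak g-4}{e}\le4e .$$
By Riemann–Hurwitz, $b(\Phi Y)-4\le(b(Y)-4)/d$.

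For a subfield $F\subset\overline{\mathbb Q}(X)$ and $p\in X$, let $I_p(F)$ be the Galois group of the completion at $p$ over the completion of $F$. Then $I_p(FF')=I_p(F)\cap I_p(F')$, so
$$\sum_p\#\big(I_p(F)\triangle I_p(F')\big)=[\overline{\mathbb Q}(X):FF']\,\big(\deg\mathrm{Ram}(FF'/F)+\deg\mathrm{Ram}(FF'/F')\big).\tag{2.5}$$
The left side satisfies the triangle inequality, and therefore so does $b$.

### 2.3. Orbifolds

For a nonzero meromorphic $N$-differential $q$ on $\mathbb P^1$ put $\alpha_q=1+\mathrm{ord}(q)/N$. Then $\sum(1-\alpha_q)=2$ and $\alpha_{\theta^*q}(z)=e_z(\theta)\,\alpha_q(\theta z)$, where $e_z$ denotes the local degree. A point is *singular* if $\alpha_q\ne1$ there.

We call $q$ *Euclidean* if $\alpha_q=1/\nu$ with $\nu$ valued in $\mathbb N\cup\{\infty\}$. In that case the finite values of $\nu$ divide $12$. There is then a quotient map $\pi:\mathbb G\to\mathbb P^1\setminus\{\nu=\infty\}$ by a finite group of group automorphisms, and $\pi^*q$ is translation invariant.

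The map $f$ is exceptional exactly when $\nu(fz)=e_z(f)\nu(z)$ for some $\nu:\mathbb P^1\to\mathbb N\cup\{\infty\}$ equal to $1$ off a finite set [Mi]. We then write $q_f$ for the corresponding Euclidean $12$-differential.

**Lemma 2.2.** (a) *If $z$ has infinite backward orbit, then $\#f^{-k}(z)\ge d^{k-6}$.*

(b) *If $f^*q/q$ is constant, then $f$ is exceptional and $\alpha_q=\alpha_{q_f}$.*

*Proof.* (a) The numbers $N_k=\#f^{-k}(z)$ satisfy $N_{k+1}-2\ge d(N_k-2)$. If $N_6\le2$, then four consecutive $N_k$ are equal. This gives three sets $f^{-k}(z)$ of equal size inside the set of totally ramified values, which has at most two elements. Two of the three sets coincide, so the backward orbit is finite. Hence $N_6\ge3$.

(b) We have $\alpha_q(z)=e_z\alpha_q(fz)$. Thus $\alpha_q=0$ at points with finite backward orbit. Every other point has a nonsingular iterated preimage, so $1/\alpha_q$ is a positive integer there. ∎

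## 3. Correspondences with little branching and Euclidean orbifolds

**Lemma 3.1.** *There are constants $c_1,c_2$ with the following property. Let $\theta$ be a rational function. Suppose the equivalence relation $\theta(x)=\theta(y)$ is generated by correspondences other than $\Delta$, each with $b\le12$, of total degree at least $c_2$. Then there is a Euclidean $12$-differential $q$ such that $q_\theta:=\theta^*q$ has at most $c_1$ singular points.*

*Proof.* Let $n=\deg\theta$. The generators and their transposes make a generic fibre into a connected graph of valency $N\ge c_2$. The monodromy group acts transitively on it. Its orbits on pairs of vertices are the components $W$ of the relation.

For a set $A$ of vertices, let $\partial_WA$ be the number of pairs in $W$ with exactly one member in $A$, divided by $\deg W$. For a point $a$ of the target, let $e_a(y)$ be the length of the cycle through $y$ of the local monodromy at $a$. For each generator,
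$$\sum_a\sum_{(y,y')\in W}\Big|\frac1{e_a(y)}-\frac1{e_a(y')}\Big|\le b(W)\deg W.$$
So for each integer $t\le100$, the sets $A_a=\{e_a\le t\}$ satisfy $\sum_a\partial_WA_a\le K:=12\cdot100\cdot101$.

We apply the argument of Coulhon and Saloff-Coste [CS]. Let $A$ be the smaller of $A_a$ and its complement. Balls of radius $r$ have at least $\min(n,rN/3)$ elements. So they have at least $2|A|$ elements for some $r\le1+6|A|/N$. The mean of $\partial_WA$ over the components $W$ making up such a ball, weighted by degree, is then at least $|A|$. By the triangle inequality each term is at most $rK$. If $c_2\ge12K$, this gives $|A|\le2K$. We may therefore take $r=1$, and summing over $a$ gives
$$\sum_a\min(|A_a|,n-|A_a|)\le K.$$

Let $\nu(a)$ be the least $t\le100$ with $\#\{e_a\le t\}>n/2$, and $\nu(a)=\infty$ if there is none. Apart from $O(1)$ pairs $(a,y)$, we have $e_a(y)=\nu(a)$ when $\nu(a)$ is finite, and $e_a(y)>100$ otherwise. Let $P$ be the number of points above $\{\nu=\infty\}$. Riemann–Hurwitz gives
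$$\sum_a\big(1-1/\nu(a)\big)=2+P/n+O(1/n).$$
Hence $\nu=\infty$ at no more than two points, and $P\le n/50+O(1)$. A sum of this shape that is not $2$ is at most $2-1/100$ or at least $2+1/42$. For $c_2$ large it therefore equals $2$, and $P=O(1)$. Take $q$ with $\alpha_q=1/\nu$. ∎

**Lemma 3.2.** *Let $q$ be a $12$-differential with $\alpha_q\ge0$. Suppose that $\deg\theta>36c_1$ and that $\theta^*q$ has at most $c_1$ singular points. Then every $z$ with $\alpha_q(z)>0$ has more than $2c_1$ nonsingular preimages. In particular $q$ is Euclidean.*

*Proof.* The sum of $\alpha_{\theta^*q}$ over the singular points is at most $c_1$. Its sum over $\theta^{-1}(z)$ is $\alpha_q(z)\deg\theta>3c_1$. ∎

The next result says that, for ordinary $f$, every subfield in the tower of iterates is close to a level of that tower.

**Proposition 3.3.** *Let $f$ be ordinary. Let $x$ be a nonconstant function on a curve $X$ of genus $\mathfrak g$, and put $x_i=f^i(x)$. Let $F\subset\overline{\mathbb Q}(X)$ be a subfield containing some $\overline{\mathbb Q}(x_n)$. If $d^m\deg x\ge2\mathfrak g-2$, then*
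$$\min\big([F(x_m):\overline{\mathbb Q}(x_m)],\ [F(x_m):F]\big)\le d^{c}.$$

*Proof.* Call these degrees $n_1(m)$ and $n_2(m)$, and suppose both exceed $d^c$. When $m$ increases by one, $n_1$ does not decrease and $n_2/n_1$ is divided by $d$. Fix $L$ with $2^L>36c_1$. After increasing $m$, we may assume that $n_1(i)\ge n_2(i)\ge d^{c-L-2}$ for $m\le i\le m+L+1$.

For such $i$ write $\overline{\mathbb Q}(x_i)\cap F=\overline{\mathbb Q}(\theta_i(x_i))$. The relation defined by $\theta_i$ is generated by the curves $(x_i,x')$, where $x'$ is conjugate to $x_i$ over $F$. Their total degree is at least $n_2-1$. Twice the genus of $F(x_i)$, minus two, is at most $n_1$. So both extensions $F(x_i)/\overline{\mathbb Q}(x_i)$ and $F(x_i)/F$ have ramification of degree at most $3n_1$. By (2.5) the generators have $b\le12$, and Lemma 3.1 gives differentials $q_i=q_{\theta_i}$.

Since $\theta_{i+1}\circ f$ is a function of $\theta_i$, so is $f^*q_{i+1}/q_i$. This quotient has degree $O(d)<\deg\theta_i$, so it is constant. Therefore $f^{L*}q_{m+L}$ and $f^{L*}q_{m+L+1}$ each have at most $c_1$ singular points.

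Suppose one of $q_{m+L},q_{m+L+1}$ has $\alpha(z)>0$. By Lemma 3.2, some preimage of $z$ under $f^L$ is nonsingular for both pullbacks, so the two values of $\alpha(z)$ agree. Hence $q_{m+L}$ and $q_{m+L+1}$ are proportional. By Lemma 2.2(b), $f$ is exceptional, a contradiction. ∎

**Corollary 3.4.** *There is a constant $c_3$ with the following property. Let $f$ be ordinary and $Y$ a correspondence with $b(Y)\le d^m$. If $\deg\Phi^nY\le d^{n-m-c_3}$ for some $n$, then $\deg\Phi^mY\le d^{c_3}$, and hence $\deg Y\le d^{m+c_3}$.*

*Proof.* Let $(x,y)$ be a generic point of $Y$, and let $F=\overline{\mathbb Q}(x_n,y_n)$. Apply Proposition 3.3 to $y$ and $F$. Here $n_2/n_1\ge d^{c_3}$, so $F'=F(y_m)$ has degree at most $d^c$ over $\overline{\mathbb Q}(y_m)$. Now apply it to $x$ and $F'$. Here $n_2/n_1\ge d^{-c}$, so $F'(x_m)$ has degree at most $d^{2c}$ over $\overline{\mathbb Q}(x_m)$. ∎

## 4. A height inequality

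In this section we prove Theorem 1.6. Let $f$ be ordinary. Let $n$ be a large absolute integer, chosen at the end; the constants do not depend on it. Put
$$\beta_k=\sum_{i=1}^kd^{-i}f^i_*\mathrm{Ram}f+2d^{-k}[\infty],\qquad m_0=\mathrm{Ram}f+\beta_n-f^*\beta_{n+1}.$$
Each $\beta_k$ has mass $2$, and $\mathrm{mass}|\beta_k-\beta_{k'}|\le4d^{-k}$ for $k'\ge k$. The divisor $m_0$ has degree zero and is supported on $M\ll d^2n$ points. Also
$$\hat h(|m_0|)\le(2n+2)h_{\rm crit},\qquad f_*|m_0|\le2d\,\beta_{n+1}.\tag{4.1}$$

**Lemma 4.1.** *We have $\mathrm{mass}|m_0|\ge(dn)^{-c}$.*

*Proof.* Put $\kappa=1-\beta_n$. Then $|e_z\kappa(fz)-\kappa(z)|\le\xi:=\mathrm{mass}|m_0|+4d^{1-n}$ for all $z$.

Let $z$ have infinite backward orbit. By Lemma 2.2(a), it has a preimage under some $f^k$ outside the support of $\beta_n$, with $d^k\le R\ll d^8n$. So $|\kappa(z)-1/\nu(z)|\le R\xi$ for an integer $\nu(z)\le R$. Put $\nu=\infty$ at the remaining points.

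If $\xi<R^{-4}/10$, these inequalities force $\nu(fz)=e_z\nu(z)$, with $\nu=1$ off a finite set. Then $f$ is exceptional. So $\xi\ge R^{-4}/10$, and the lemma follows for large $n$. ∎

Write $m_0=s(m^+-m^-)$, where $m^\pm$ are probability measures with disjoint supports and $s\ge(dn)^{-c}$. Put $U^\pm=U_{m^\pm}$, $V=\min(U^+,U^-)$ and $E_v=\|\nabla V\|^2$.

Let $\chi_v=\int\log|f'|\,d\mu$ be the Lyapunov exponent. Then $\log|f'|=\chi_v-U_{\mathrm{div}f'}$, so the product formula gives
$$\sum_v\chi_v=h_{\rm crit}.\tag{4.2}$$

**Lemma 4.2.** *We have $\sum_vE_v\le(dn)^c(1+h_{\rm crit}+d^{-n/2}H)$.*

*Proof.* Let $A_k=\bigcup_{i\le k}f^i(\mathrm{Crit}f\cup\{0,\infty\})$ and $r_k(x)=\min_{a\in A_k}|x-a|$.

Consider the inverse branch of $f$ sending $f(x)$ to $x$. At infinite places it converges on the disc of radius $r_{k+1}(fx)$. At finite places it converges on the disc of radius $(2d)^{-\varepsilon_v}r_{k+1}(fx)$. Indeed, by the theorem of Dwork, Robba, Schmidt and van der Poorten (see [BB, §4]), an algebraic power series of degree $d$ converges up to the nearest zero of its discriminant if $p>d$, and loses at most a factor $dp^{1/(p-1)}$ in radius if $p\le d$.

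The branch omits $A_k$. Using Koebe's theorem at infinite places, we get
$$\log|f'|+\log r_k-\log r_{k+1}\circ f\ge-\varepsilon_v\log2d.$$

Let $K=\lceil d^{n/2}\rceil$, let $\rho$ be the mean of $\log r_k$ over $k<K$, and put $\varphi=\log|f'|+\rho-\rho\circ f$. Then
$$\varphi\ge-\varepsilon_v\log2d-K^{-1}\log(r_0/r_K)\circ f.$$
By (2.2), $\int\log(r_0/r_K)\,d\mu\ll H_v\log(dK)$. Since $\int\varphi\,d\mu=\chi_v$, equation (4.2) gives
$$\sum_v\|\varphi\|_1\ll h_{\rm crit}+d^2+H\log(dK)/K.$$

Put $S_k=\mathcal L^k\log|(f^k)'|$. Then $S_k=k\chi_v-U_{\beta_k-2[\infty]}$, and also $S_k=\sum_{i=1}^k\mathcal L^i\varphi+\rho-\mathcal L^k\rho$. Hence
$$-U_{m_0}=\log|f'|+S_n-S_{n+1}\circ f=\sum_{i=0}^n\mathcal L^i\varphi-\sum_{i=1}^{n+1}(\mathcal L^i\varphi)\circ f-\mathcal L^n\rho+(\mathcal L^{n+1}\rho)\circ f.$$
Up to a constant, $\rho$ is the potential of a measure of total variation $O(dK)$. So by (2.3),
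$$\|U_{m_0}\|_1\ll n\|\varphi\|_1+d^{1-n}KH_v.$$

Finally, $V=U_\sigma+\int V\,d\mu$ for a probability measure $\sigma$, and $-\int V\,d\mu=\frac12\|U^+-U^-\|_1$. We have
$$\int V\,d\sigma\le\int U^+d\sigma=\int U_\sigma\, dm^+\le\int U^-dm^+-\int V\,d\mu.$$
Thus $E_v=\int V\,d(\sigma-\mu)\le\int U^-dm^++\|U^+-U^-\|_1$. Sum over $v$, and use (2.1), (4.1) and Lemma 4.1. ∎

The annulus $\{a<\log|z|<a'\}$ has *length* $a'-a$. At infinite places we allow any doubly connected domain; it contains a round annulus of the same length up to $O(1)$. The two components of the complement of an annulus are its *sides*. A *$w$-system* is a finite family of disjoint annuli such that every component of the complement, or *piece*, has $\mu$-mass at least $w$.

**Lemma 4.3.** *Let $w=d^{-a}$, with $a$ an absolute constant. An annulus whose two sides have $\mu$-mass at least $w$ has length at most $(dn)^c(E_v+\varepsilon_v)+wH_v$.*

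*Proof.* Suppose $\mathcal A$ is a counterexample. Step 4 below uses an absolute integer $k_1$, and we put $w_1=wd^{-k_1-1}$. Let $k$ be least such that $\vartheta=5Md^{-k}$ satisfies $12d\vartheta\le sw_1$, and put $w_2=w_1d^{-k}$. Then $d^k\le(dn)^{O(1)}$, $k\le n$ and $\vartheta<1/3$.

Each step divides lengths by at most $(dn)^{O(1)}$. So all annuli below are *long*: their length exceeds $E_v+\varepsilon_v$ by as large a power of $dn$ as we need.

*Step 1: comparing fluxes.* For an annulus $\mathcal B$ with a chosen side $\Sigma$, let $\sigma[\mathcal B]$ be the interval $[\sigma(\Sigma),\sigma(\Sigma\cup\mathcal B)]$. We claim that if $\mathcal B$ is long, then $\mu[\mathcal B]$ is within $w_2/8$ of $m^+[\mathcal B]$ or of $m^-[\mathcal B]$.

Pass to a round subannulus of length $L$ avoiding the support of $m_0$. Away from its ends, $U^+-U^-$ is an affine function of $\log|z|$ up to $O(\varepsilon_v)$. So on a subannulus of length $L/3$ we have $V=U^\pm+O(\varepsilon_v)$ for one choice of sign. By Jensen's formula, the circle mean of $U^\pm$ has derivative $(\mu-m^\pm)\{\log|z|\le t\}$. The circle mean of $V$ varies by at most $(E_vL)^{1/2}$. The claim follows.

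*Step 2: a $w_2$-system of long annuli has at most $5M$ members.* At most $M$ members meet the support of $m_0$. Each of the others partitions this support, and by Step 1 the partition is nontrivial. Fewer than $2M$ partitions occur, since the annuli are disjoint. If three annuli gave the same partition, two would have the same sign in Step 1. But their intervals $\mu[\cdot]$ are at least $w_2$ apart.

*Step 3: pulling back.* Let $R=f^j$. Any annulus can be shrunk by a factor $O(d^j)$ to an annulus $\mathcal B$ without critical values whose preimage is a disjoint union of annuli. At infinite places this is covering theory. At finite places we also avoid the values of $\log|z\circ R|$ at the vertices of the tree spanned by the zeros and poles of $z\circ R$. Lengths drop by a further factor of at most $d^j$. Pieces map onto pieces, so a $w'$-system pulls back to a $w'd^{-j}$-system.

If $\mathcal B$ is long and has $N$ preimages, Riemann–Hurwitz gives
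$$\beta_j(\Sigma)\ge1-Nd^{-j}$$
for each side $\Sigma$. This is also valid at finite places. On a preimage of degree $e$ we have $z\circ R=\text{const}\cdot\zeta^e(1+h(\zeta))$, where $|h|$ and $|\zeta h'|$ are smaller than $|e|$ in the middle. So $R^*(dz/z)$ has the same winding number there as $d\zeta/\zeta$, and the usual count of zeros and poles applies.

Take $j=k$ and use Step 2. It follows that every long annulus with sides of mass at least $w_1$ contains a long annulus whose two sides have $\beta_k$-mass at least $1-\vartheta$. Since $\beta_k$ has mass $2$, no piece of a long $w_1$-system borders three annuli. Such a system is therefore a chain.

*Step 4: finding three annuli.* Let $\varphi_0,\varphi_1$ equal $1$ on the two sides of $\mathcal A$ respectively, and decay linearly to $0$ across the adjacent third of $\mathcal A$. Their energy is at most $3/(wH_v)$. Let $P$ be a set of mass at least $w'$. By (2.3), $f^{-j}P$ meets the supports of both functions as soon as $d^{-j/2}w^{-1/2}$ is a small multiple of $ww'$.

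At most one piece of a long system meets both supports. Indeed, two connected sets crossing the middle third of $\mathcal A$ cannot be separated by a long annulus. So pulling back turns $N$ pieces into at least $2N-1$. Doing this twice, starting from $\{\mathcal A\}$, gives a $wd^{-k_1}$-system with at least five pieces.

*Step 5: the contradiction.* Choose three consecutive annuli in this chain, and shrink them as in Step 3. The region $P$ between the two outer sides has $\beta_{n+1}(P)\le2\vartheta+4d^{-k}\le3\vartheta$. By (4.1), $f^{-1}P$ has $(m^++m^-)$-mass at most $w_1/2$.

The pullback of the three annuli by $f$ is a $w_1$-system, hence a chain. It contains three consecutive annuli, one above each of the given ones, and the region they span lies in $f^{-1}P$. Two of them have the same sign in Step 1. Their intervals $m^\pm[\cdot]$ lie in a common interval of length $w_1/2$, while their intervals $\mu[\cdot]$ are at least $w_1$ apart. This contradicts Step 1. ∎

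*Proof of Theorem 1.6.* Put $\Theta_v=\sup(-G)$ and $\Theta=\sum_v\Theta_v$. Given $x\ne y$, choose a coordinate with $\log|z|=\lambda(\cdot,y)-\lambda(\cdot,x)$, and let $F(t)=\mu\{\log|z|\le t\}$. Then
$$-G(x,y)=\iint\log|z-z'|\,d\mu\, d\mu-\int\log|z|\,d\mu\le\int F(1-F)\,dt+\varepsilon_v.$$
Lemma 4.3 bounds the length of the range where $w\le F\le1-w$. By (2.2), the remaining range contributes $O(w^{1/2}H_v)$. With Lemma 4.2 we obtain
$$\Theta\le(dn)^c(1+h_{\rm crit}+d^{-n/2}H)+O(w^{1/2}H),$$
where the last implied constant does not depend on $a$.

For distinct preperiodic points, (2.1) gives $\sum_v|G_v|\le2\Theta$. Since
$$\log|z|=G(z,\infty)-G(z,0)-G(1,\infty)+G(1,0),$$
preperiodic points have Weil height at most $4\Theta$. The map $f$ is determined by its values at $2d+1$ of them, so Cramer's rule gives $H\ll d^3(\Theta+1)$. Choosing first $a$ and then $n$ large, we can absorb both terms containing $H$. Hence $H\le d^c(1+h_{\rm crit})$. ∎

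## 5. Contact with the diagonal

### 5.1. An upper bound

Let $v$ be finite. We represent points of the Berkovich line by elements $x$ of an algebraically closed valued extension of $\mathbb C_v$. Put $\mathrm{diam}\,x=\inf_{a\in\mathbb C_v}|x-a|$. In this section $r_n(x)$ denotes the distance from $x$ to $f^{-n}\{0,\infty\}$. Define the *depths*
$$t(x,y)=\log^+\frac{\mathrm{diam}\,x}{|x-y|},\qquad t_n(x,y)=\log^+\frac{r_n(x)}{|x-y|}\ \ge t(x,y).$$

Let $W$ be a union of distinct correspondences other than $\Delta$, of total degree $N$. Let $\eta(W)$ be the mean of their heights, weighted by degree. The *contact* of $W$ is
$$J(W)=\sum_{(z,z)\in W\cap\Delta}\hat h(z)+\sum_{v\nmid\infty}\int\sum_{y\in W(x)}t(x,y)\,d\mu(x),$$
where intersections are counted with multiplicity. We call the two terms *horizontal* and *vertical*. Define $J_n(W)$ in the same way, using $t_n$.

**Lemma 5.1.** *Suppose $\eta(W)\le\delta H$ with $\delta\le1$.*

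(a) *We have $J_n(W)\ll\big((\delta+1/N)^{1/3}+d^{-n}\big)NH$.*

(b) *If $W$ is irreducible and $\Phi W\ne\Delta$, then $J_n(\Phi W)/\deg\Phi W\ge J_{n+1}(W)/N$.*

(c) *Every $(z,z')\in W(\overline{\mathbb Q})$ satisfies $\hat h(z')\le N\hat h(z)+O(N\delta^{1/3}H)$.*

*Proof.* Let $P$ be an equation of $W$, and $\|P\|$ its canonical norm. Put
$$p_v(x)=\int\log\|P(x,y)\|\,d\mu(y),\qquad p_v^*(x)=\sup_y\log\|P(x,y)\|.$$
Mahler's formula says that $\sum_v\int\log\|R\|\,d\mu$ is the total canonical height of the zeros of a binary form $R$. It gives
$$\sum_vp_v(z)=\sum_{z'\in W(z)}\hat h(z')-N\hat h(z).$$
Moreover $\sum_v\int p_v\,d\mu=N\eta(W)$, and $p_v-\int p_v\,d\mu=-NU_\sigma$ with $\sigma=\pi_{1*}\pi_2^*\mu/N$. So (c) follows from (2.4) and Lemma 2.1.

Now let $z$ run through a generic sequence of preperiodic points. Their Galois orbits equidistribute [BR, FR1]. So the fibre $W(z)$ consists of $N$ distinct points whose mean height tends to $\eta(W)$. We have $\log\|P(z,y)\|=p_v(z)-\sum_{z'\in W(z)}G(y,z')$. Lemma 2.1 and the lower semicontinuity of $p_v^*$ give
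$$\sum_v\int p_v^*\,d\mu\ll(\delta+1/N)^{1/3}NH.\tag{5.1}$$

At infinite places, $\log\|P(x,x)\|\le p_v^*(x)$. At a finite place, let $\rho$ be the retraction onto the tree $T$ spanned by $f^{-n}\{0,\infty\}$, and let $\hat u$ be the logarithmic potential of $\mu$. Jensen's formula on the disc of radius $r_n(x)$ about $x$ gives
$$\log\|P(x,x)\|+\sum_{y\in W(x)}t_n(x,y)\le p_v^*(x)+N\big(\hat u(\rho x)-\hat u(x)\big).$$

The last bracket has integral $\|\mu-\rho_*\mu\|^2$. This is at most $\|\mu-\sigma\|^2$ for every probability measure $\sigma$ on $T$. Taking for $\sigma$ the normalized pullback of the Gauss point by $f^n$ bounds it by $d^{-n}H_v$. Now (a) follows from (5.1) and Mahler's formula for $P(x,x)$.

For (b), the cycle $\Phi_*W$ has degree $dN$, and $\Phi$ multiplies heights by $d$. This handles the horizontal term. For the vertical term, $\Phi$ pushes the normalized measure $\pi_1^*\mu$ on $W$ to the corresponding measure on $\Phi W$, and $t_n(fx,fy)\ge t_{n+1}(x,y)$ by Schwarz's lemma. ∎

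### 5.2. A curve of large genus and large contact

**Lemma 5.2.** *Let $Y$ be an irreducible curve over $\mathbb C_v$ with dominant projections, and let $y\in Y(x)$. Then $\sum_{y'\in Y(x')}t(y,y')\ge t(x,x')$.*

*Proof.* Let $t=t(x,x')>0$. By factoring, every $Q\in\mathbb C_v[X]$ satisfies $|Q(x')-Q(x)|\le e^{-t}|Q(x')|$.

Take $a\in\mathbb C_v$ and expand an equation $P$ of $Y$ about $a$ in the second variable. Since $P(x,y)=0$, the value $|P(x',y)|$ is at most $e^{-t}$ times the Gauss norm of $P(x',\cdot)$ on the disc of radius $|y-a|$ about $y$. Apply Jensen's formula and let $|y-a|\to\mathrm{diam}\,y$. ∎

For a rational function $\theta$, let $\mathrm{wild}_\theta(x)$ be the sum of $t(x,x')$ over the $x'\ne x$ with $\theta(x')=\theta(x)$. Suppose $\mathrm{diam}\,x>0$. Then $\theta$ maps the open disc of radius $\mathrm{diam}\,x$ about $x$ onto the corresponding disc about $\theta(x)$, with some degree $m$. By Jensen's formula, and since $|\theta'|$ is constant on the disc,
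$$\mathrm{wild}_\theta(x)=\log\frac{\mathrm{diam}\,\theta(x)}{|\theta'(x)|\,\mathrm{diam}\,x}\le-\log|m|_v.\tag{5.2}$$
The disc is connected, so $m$ divides the order of the monodromy group of $\theta$.

Let $Z_k$ be the curve $f^k(x)=f^k(y)$ with $\Delta$ removed. By (5.2) and the chain rule, $J(Z_k)=k\Lambda$, where
$$\Lambda=h_{\rm crit}+\sum_{v\nmid\infty}\int\mathrm{wild}_f\,d\mu.$$

**Lemma 5.3.** *We have $\Lambda\ge\frac12\log d$. If $f$ is ordinary, then $\Lambda\ge d^{-c}H$.*

*Proof.* At infinite places $\chi_v\ge\frac12\log d$, by Ruelle's inequality. By (4.2), it is enough to show that $\chi_v+\int\mathrm{wild}_f\,d\mu\ge0$ at finite places. Since $\mu$ is ergodic [FR2], $\mathrm{diam}$ is either positive almost everywhere or zero almost everywhere.

In the first case $\log|f'|+\mathrm{wild}_f$ is an integrable coboundary by (5.2), so its integral vanishes.

In the second case, suppose $\chi_v<0$. The map $f$ is a similarity on a chordal disc about $x$ whose radius is proportional to the chordal derivative $f^\#(x)$. For almost every $x$, Birkhoff's theorem shows that $f^\#(f^jx)=e^{o(j)}$ and that $(f^j)^\#(x)$ decays exponentially. So all iterates are injective on a fixed disc about $x$. This disc then has measure zero, which is absurd.

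The second assertion follows from the first and Theorem 1.6. ∎

**Proposition 5.4.** *There is an absolute $k$ such that, for ordinary $f$, some component of $Z_k$ has genus at least $2$ and contact at least $d^{-k}\Lambda$.*

*Proof.* Otherwise the components of genus at least $2$ have total contact less than $\Lambda$. Each $Z_i\setminus Z_{i-1}$ with $i\le k$ then contains a component of genus at most $1$.

Let $\theta$ be the quotient of $\mathbb P^1$ by the relation generated by all components of $Z_k$ of genus at most $1$. For $k\ge c_2$, Lemma 3.1 applies to $\theta$. The map $\Phi$ sends each generator to a generator or to $\Delta$. So $f^*q_\theta/q_\theta$ is a function of $\theta$. It has degree $O(d)$, and it is nonconstant by Lemma 2.2(b). Hence $\deg\theta\ll d$.

Let $i=\lceil36c_1\rceil$, and write $\theta=\theta''\circ\theta'$, where $\theta'$ generates $\overline{\mathbb Q}(\theta,f^i)$. Then $\deg\theta'>i$. By Lemma 3.2, $\theta''$ is a covering of Euclidean orbifolds. Its monodromy group therefore has order at most $6(\deg\theta)^2$.

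Consider the components of $\theta(x)=\theta(y)$ outside $Z_i\cup\Delta$. Their contact is at least $(k-i-1)\Lambda$. They meet $\Delta$ in $O(d)$ points, each of height at most $h_{\rm crit}/d$. By (5.2) for $\theta''$ and the product formula, their vertical contact is $O(\log d)$. So their contact is $O(\Lambda)$, which is a contradiction for large $k$. ∎

**Proposition 5.5.** *There is a constant $c_4$ with the following property. Let $f$ be ordinary and $M\ge d$. Then there is a component $Z$ of some $Z_j$, with $d^j\le M^{c_4}$ and $b(Z)\ge4M$, for which the following holds.*

*Let $Y$ be a correspondence of degree at most $M$ with $\eta(Y)\le\delta H$, where $\delta\le d^{-n}M^{-c}$. Let $(x,y)$ and $(x,x')$ be generic points of $Y$ and $Z$. Then there is $y'\in Y(x')$ such that the correspondence $W=(y,y')$ equals $\Delta$ or satisfies*
$$J_n(W)\ge M^{-c_4}H\deg W.$$
*In either case $\deg W\le M^{c_4}$ and $\eta(W)\le4\delta H$.*

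*Proof.* Let $Z'$ be the component given by Proposition 5.4, and let $i$ be least with $d^{i-k}\ge M$. By Lemma 5.2 applied to $f^{-i}$, we have $J(\Phi^{-i}Z')\ge J(Z')$. So some component $Z$ of $\Phi^{-i}Z'$ has $J(Z)\ge M^{-O(1)}H$. Also
$$b(Z)-4\ge d^i(b(Z')-4)\ge4M.$$
The bounds on $\deg W$ and $\eta(W)$ hold for every $y'$, because $\eta(Z)=0$. We may assume that no choice of $y'$ gives $\Delta$.

Suppose first that half of $J(Z)$ is horizontal. Then $Z$ contains a point $(z,z)$ with $\hat h(z)\ge M^{-O(1)}H$. Choose a place of $\Omega$ at which $x=x'=z$, and let $z_1$ be the value of $y$ there. Some $y'$ also takes the value $z_1$. By Lemma 5.1(c), $\hat h(z_1)\ge M^{-O(1)}H$, which suffices.

Suppose instead that half of $J(Z)$ is vertical. By (5.2), the depths on $Z$ are at most $\log d^j$, and they vanish unless $\varepsilon_v=1$. For each of the at most $M$ possible curves $W$, let $\varphi_W(y)$ be the mean of $t_n(y,\cdot)$ over $W(y)$.

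On the curve with function field $\overline{\mathbb Q}(x,y,x')$, the normalized measure $x^*\mu$ projects to the normalized measure $\pi_1^*\mu$ on $Z$. Under $y$ it projects to $\sigma_Y$. So Lemma 5.2 gives a curve $W$ with
$$\sum_{v\nmid\infty}\varepsilon_v\int\min(1,\varphi_W)\,d\sigma_Y\ge M^{-O(1)}H.$$

It remains to replace $\sigma_Y$ by $\mu$. Let $P_l(y)$ be the Taylor coefficients, along the diagonal, of an equation of $W$. Then
$$\varphi_W\deg W=\log\max_l|P_l|r_n^l-\log|P_0|.$$
So $dd^c\varphi_W$ has total variation $O(d^n)$, and $\|\nabla\min(1,\varphi_W)\|^2\ll d^n$. By (2.4), the replacement changes the sum by $O((d^{n+1}\delta H)^{1/2})$, which is negligible. ∎

## 6. A height gap for correspondences

Throughout this section $f$ is ordinary.

**Proposition 6.1.** *There is a constant $c_5$ such that, if $\deg Y\le e$ and $\eta(Y)\le(de)^{-c}H$, then $\deg Y\le d^{c_5}\max(1,b(Y))$.*

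*Proof.* Let $m\ge0$ be least with $d^m\ge b(Y)$, and put $M=e^2d^{m+2c_3}$. Take $Z$ and $W$ from Proposition 5.5. Note that $\deg Z\ge M$. Choose $l\ge m$ with $d^l\le M^{O(1)}$, $d^l\ge b(W)$ and $\Phi^lZ=\Delta$.

Fix a large power of $M$, and consider those $l'$ for which $d^{l'}$ is at most this power. Take $d^n$ to be a still larger power, which is allowed if $c$ is large. By Lemma 5.1(a) and (b), $\deg\Phi^{l'}W\ll M^{3c_4}$ for all these $l'$. Corollary 3.4 then gives $\deg\Phi^lW\le d^{c_3}$.

The pair $(x',y')$ has at least $M/e$ conjugates over $\overline{\mathbb Q}(x,y)$, and they all lie on $Y$. On them $f^l(x')$ is constant, and $f^l(y')$ takes at most $d^{c_3}$ values. So $Y\to\Phi^lY$ has degree at least $M/(ed^{c_3})$. It follows that $\deg\Phi^lY\le d^{l-m-c_3}$. Apply Corollary 3.4 once more. ∎

Let $\mathcal S(\delta)$ be the set of correspondences of genus at most $1$, degree at most $4d^{c_5}$ and height at most $\delta H$. A *word of length $r$* is a component of a composition of $r$ members of $\mathcal S(\delta)$.

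**Corollary 6.2.** (a) *For each $e$ there is $m$, with $d^m\le d^ce$, such that the following holds. If $\deg Y\le e$ and $\eta(Y)\le\delta H$ with $\delta\le(de)^{-c}$, then $\Phi^mY\in\mathcal S(d^m\delta)$.*

(b) *If $\delta\le(dr)^{-c}$, a word of length $r$ has height at most $r^2\delta H$ and degree at most $4rd^{c_5}$.*

*Proof.* (a) We have $b(\Phi^mY)\le4+4ed^{-m}\le5$. So $\deg\Phi^mY\le5d^{c_5}$ by Proposition 6.1. The same bound on $b$ then forces the genus to be at most $1$, and we apply Proposition 6.1 again.

(b) The triangle inequalities bound the height and give $b\le4r$. By induction on $r$ the degree is at most $16rd^{2c_5}$, so Proposition 6.1 applies. ∎

**Proposition 6.3.** *There is a constant $c_6$ such that the members of $\mathcal S:=\mathcal S(d^{-c_6})$ have total degree at most $d^c$.*

*Proof.* Let $\mathcal Y$ be a finite symmetric union of members of $\mathcal S$, of degree $N$. Call a branch *unramified* if both projections are unramified on it. For $z,z'\in\mathbb P^1(\overline{\mathbb Q})$, let $NQ(z,z')$ be the number of unramified branches of $\mathcal Y$ through $(z,z')$.

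The matrix $Q$ is symmetric, and its row sums are at most $1$. Since the genera are at most $1$, the row sums fall short of $1$ by at most $6$ in total. Intersecting $\mathcal Y$ with a polar curve gives $\sum NQ(NQ-1)\le2N^2$. Hence, for every finite set $X$,
$$\sum_{z,z'\in X}Q(z,z')^2\le2+|X|/N.\tag{6.1}$$

Let $R$ be an integer of size $c\log d$. Words of length at most $R$ have degree at most $K=4Rd^{c_5}$. We construct finite sets $X_1,\dots,X_4$ successively. Put
$$M_i=100\Big(10RK^3+\sum_{i'<i}|X_{i'}|\Big),$$
and let $Z^{(i)}$ be the curve given by Proposition 5.5 for $M_i$. Take $d^n$ to be a suitably large power of $M_i$. By Lemma 5.1(a), all the curves $W\ne\Delta$ which that proposition produces from words of length at most $R$ have total degree $O(M_i^{3c_4})$. Let $X_i$ be the set of branch points of $\pi_1$ on these curves and on $Z^{(i)}$, and let $X=\bigcup X_i$.

Then $|X|\le(dR)^{O(1)}$. So we can choose $R$ with $0.9^R|X|\le0.01$, and then choose $c_6$ large enough for the preceding steps.

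Let $\beta_i(z)\le1$ be the ramification of $\pi_1:Z^{(i)}\to\mathbb P^1$ above $z$, divided by $\deg Z^{(i)}$. Its total mass is $\omega_i\ge M_i$.

Fix a word $Y$ of length at most $R$. Let $\Sigma$ be the set of first coordinates of the ramification points of $\pi_2$ on $Y$, so $|\Sigma|\le2K^2$. Call a ramification point $\zeta$ of $\pi_1$ on $Z^{(i)}$ *useful* if $e_\zeta>K$ or $\pi_2(\zeta)\notin\Sigma$. The other ramification points contribute at most $2K^3$ to $\beta_i$.

Suppose a useful $\zeta$ lies above $z$, and $Y$ has an unramified branch through $(z,z')$. We claim that $z'\in X_i$. Embed $\Omega$ in the field of Puiseux series at $z$. Let $y$ represent the branch, let $x'$ represent $\zeta$, and take $y'$ from Proposition 5.5. If $y'$ were a power series, $e_\zeta$ would divide the ramification index of $\pi_2$ on the branch $(x',y')$ of $Y$. This is impossible, as $\zeta$ is useful. So $W=(y,y')$ is branched above $z'$, which proves the claim.

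Now run the walk $Q$ from $\beta_i$, stopping it when it leaves $X_i$. Its distribution stays bounded by $1$, so ramified branches remove mass at most $6$ at each step. Write the $r$-fold composition of $\mathcal Y$, divided by $N^r$, as $\sum p_YY/\deg Y$. From any starting point, the paths whose composite branch lies on $Y$ have weight at most $p_Y$. By the claim, mass at most $2K^3$ leaves $X_i$ at each step.

Let $Q_X$ be the restriction of $Q$ to $X$, and put $v_i=Q_X^R\beta_i/\omega_i$. Then $v_i\ge0$ has mass at most $1$, and it has mass at least $0.98$ on $X_i\setminus\bigcup_{i'<i}X_{i'}$. So $v_1,\dots,v_4$ remain linearly independent after perturbations of $\ell^1$-norm at most $0.01$.

If $N\ge|X|$, then by (6.1) at most three eigenvalues of $Q_X$ exceed $0.9$ in absolute value. Each $v_i$ is within $0.9^R|X|$ of the span of the corresponding eigenvectors, a contradiction. Hence $N<|X|$. ∎

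*Proof of Theorem 1.5.* By Corollary 6.2(a), it is enough to show that the least positive height in the finite set $\mathcal S$ is at least $d^{-c}H$. Suppose not, and let $Y$ attain it. Put $\ell_0=\ell(Y)$ and $Y_i=\Phi^iY$, so that $\ell(Y_i)=d^{i/2}\ell_0$.

Let $j$ be a large absolute integer, chosen at the end. We may assume that $\eta(Y_j)/H$ is at most any prescribed negative power of $d$. Below, $K$ denotes a power of $d$ whose exponent does not depend on $j$.

*Step 1: a finite relation.* For $i\le j$ choose $\gamma_i\in\mathrm{Aut}(\Omega/\overline{\mathbb Q})$ with $(x,\gamma_ix)\in Y_i$. Let $\Gamma$ be the group generated by the $\gamma_i$ and the stabilizer of $x$. If $\gamma\in\Gamma$ involves $r$ letters $\gamma_i^{\pm1}$, then $(x,\gamma x)$ is a word of length $r$.

Let $N_0$ be the total degree of $\mathcal S$. By Corollary 6.2 there is $m$, with $d^m\le K$, such that $(f^mx,\gamma f^mx)\in\mathcal S$ whenever $r\le N_0+1$. These $\gamma$ give at most $N_0$ values $\gamma f^mx$. So the set of values stops growing for some $r\le N_0$, and it is the whole orbit. Hence $\Gamma x$ has at most $K$ elements. In other words, $Y_0,\dots,Y_j$ generate the relation defined by a rational function $\theta$ of degree at most $K$.

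By Corollary 6.2(a) and the minimality of $Y$,
$$\theta(u)=\theta(u')\ \Longrightarrow\ \ell(u,u')=0\ \text{ or }\ \ell(u,u')\ge\ell_0/K.\tag{6.2}$$

*Step 2: an algebraic group.* Let $a=\lceil36c_1\rceil$ and $\ell_1=d^{a/2}\ell_0$. The components of this relation with $\ell\le\ell_1$ generate a subrelation, defined by a right factor $\theta'$ of $\theta$. We have $\deg\theta'>a$, and
$$\theta'(u)=\theta'(u')\ \Longrightarrow\ \ell(u,u')\le K\ell_1.\tag{6.3}$$
By Lemmas 3.1 and 3.2, $q_\theta=\theta'^*q'$ with $q'$ Euclidean. Let $\pi:\mathbb G\to\mathbb P^1$ be the associated quotient map, and $\omega$ an invariant differential on $\mathbb G$.

*Step 3: three translations.* Put $a'=12^3$, and choose integers $t_1<t_2<t_3\le j-a'$. Choose $z_k\in\mathbb G(\Omega)$ with $\pi(z_k)=\theta'(f^{t_k}x)$.

For $i\le a'$, the automorphism $\gamma_i$ fixes $\theta(f^{t_k}x)$. It therefore multiplies $z_k^*\omega$ by a twelfth root of unity. Two indices $i\ne i'$ give the same three roots. So $\gamma=\gamma_{i'}^{-1}\gamma_i$ fixes all three differentials, and
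$$\gamma z_k=z_k+\tau_k\qquad\text{with }\tau_k\in\mathbb G(\overline{\mathbb Q}).$$

We have $0<\ell(x,\gamma x)\le2d^{a'/2}\ell_0$. The integers $r$ with $\ell(x,\gamma^rx)=0$ form a subgroup $p\mathbb Z$, with $1<p\le K$. Replacing $\gamma$ by a power, we may assume that $p$ is prime. By (6.2),
$$\ell_0/K\le\ell(x,\gamma^rx)\le2Kd^{a'/2}\ell_0\qquad(0<r<p).\tag{6.4}$$
Since $\ell(x,\gamma^px)=0$, the automorphism $\gamma^p$ fixes $\theta'(f^{t_k}x)$. Thus $\pi(z_k+p\tau_k)=\pi(z_k)$. The deck group of $\pi$ contains no nontrivial translation, so $p\tau_k=0$.

*Step 4: the contradiction.* The group $\mathbb G[p]$ has rank at most two. So for some $k$ we have $\tau_k=\sum_{i<k}r_i\tau_i$ with $0\le r_i<p$.

Let $z\in\mathbb G(\Omega)$ be nonconstant. Move the pair $(f^{t_i}x,\gamma^{r_i}f^{t_i}x)$ by an automorphism of $\Omega$ sending $z_i$ to $z$. This gives a pair lying over $(\pi(z),\pi(z+r_i\tau_i))$, whose distance is at most $2Kd^{(t_i+a')/2}\ell_0$.

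We join $f^{t_k}x$ to $\gamma f^{t_k}x$ by at most two such pairs and three applications of (6.3). With $t_0=0$, inequality (6.4) gives
$$d^{t_k/2}\ell_0/K\le4Kd^{(t_{k-1}+a')/2}\ell_0+3Kd^{a/2}\ell_0.$$
This is false once the gaps $t_k-t_{k-1}$ exceed an absolute constant, and we choose $j$ accordingly. ∎

## 7. Proof of Theorem 1.3

Normalize $f_1,f_2$ as in §2.1. Write $d_i$, $H_i$ and $\bar L_i$ for the associated data. Put
$$H=\max(H_1,H_2),\qquad I(C)=\pi_1^*\bar L_1\cdot\pi_2^*\bar L_2.$$

For exceptional maps we use the effective Bogomolov theorems of Amoroso–David [AD] and David–Philippon [DP], in the following form. Put $h_0(\mathbb G_m)=1$, and $h_0(E)=\max(1,h(j_E))$ for an elliptic curve $E$. *An irreducible curve in $\mathbb G^2$ of bidegree at most $(e,e)$ that is not a coset has essential minimum at least $(2e)^{-c}h_0(\mathbb G)$.*

**Proposition 7.1.** *If $C$ is not weakly special, then $I(C)\ge(dD)^{-c}H$.*

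*Proof.* By symmetry, assume $H=H_1$. For nonconstant $x\in\Omega$, choose $y$ and $Tx$ such that $(x,y)$ and $(Tx,f_2y)$ lie on $C$. Then $\deg Tx=d_2\deg x$. So $u=f_1^6(Tx)$ and $w=T(f_1^6x)$ define a correspondence $Y$ of degree at most $d^7D^4$.

On a common curve, put $\bar M_i(x)=x^*\bar L_i/\deg x$, and let $|\cdot|$ be the Hodge seminorm. The number $\varrho=|\bar M_1(x)-\bar M_2(y)|$ satisfies $\varrho^2=2I(C)/(\deg\pi_2\deg x)$. Since $\bar M_i(f_ix)=\bar M_i(x)$, the triangle inequality gives
$$(1-2^{-1/2})\varrho\le|\bar M_1(x)-\bar M_1(u)|\le2\varrho,\qquad|\bar M_1(x)-\bar M_1(w)|\le(1+2^{-1/2})\varrho/8.$$
Hence $|\bar M_1(u)-\bar M_1(w)|\asymp\varrho$. This means that
$$\eta(Y)\asymp d_1^6d_2\,I(C)/\deg\pi_2,$$
where $\eta$ is taken with respect to $f_1$.

Suppose $f_1$ is ordinary. If $I(C)=0$, the complex measures $\pi_1^*\mu_{f_1}$ and $\pi_2^*\mu_{f_2}$ are proportional. By [MS, Theorem 3.1], such proportionality implies that $C$ is weakly special. So $I(C)>0$, and Theorem 1.5 gives the result.

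Suppose $f_1$ is exceptional. Its preperiodic points, apart from at most two, are images of torsion points. So they have Weil height $O(h_0(\mathbb G_{f_1}))$, and interpolation gives $H_1\ll d^3h_0(\mathbb G_{f_1})$. A lift of $Y$ to $\mathbb G_{f_1}^2$ has essential minimum $O(\eta(Y))$. We are done unless this lift is a coset for every choice of branches.

In that case $w^*q\propto u^*q$ for all choices, where $q=q_{f_1}$ and $\propto$ means equality up to a constant factor. Taking the norm along $\pi_2$ gives a differential $q'$ with $y^*q'\propto x^*q^{\deg\pi_2}$ at generic points of $C$. Put $\phi=f_2^*q'/q'$. The relation $w^*q\propto u^*q$ becomes $\phi(y_1)\propto\phi(y)$, where $(f_1^6x,y_1)\in C$. Since $\deg y_1\ne\deg y$, the function $\phi$ is constant.

By Lemma 2.2(b), $f_2$ is exceptional and $x^*q_{f_1}\propto y^*q_{f_2}$. A lift of $C$ is then tangent to a translation-invariant line field, so it is a coset. This contradicts the hypothesis. ∎

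It remains to pass from the height of $C$ to a count of points. The argument is standard; compare the quantitative Zhang inequality of Mavraki and Yap, recalled in [JY, §2].

*Proof of Theorem 1.3.* Let $T\ge1$. Choose $a,b$ with $d_1^a,d_2^b\in[T,dT]$, and let $C'=(f_1^a,f_2^b)(C)$. Let $P$ be an equation of $C'$, and let $D'\le dTD$ be the larger of its two degrees. The projection formula and (2.1) give
$$\frac{T\,I(C)}{dD}\le\frac{I(C')}{D'}\le\frac{h(P)}{D'}+O(H).\tag{7.1}$$

Suppose $C$ has more than $4(dT)^2D'^2$ points with $\hat h_\Phi\le\epsilon$. Then $C'$ has more than $4D'^2$ points of Weil height at most $h_1=dT\epsilon+O(H)$. By Bézout's theorem, the forms of bidegree $(2D',2D')$ vanishing at these points are exactly the multiples of $P$.

This subspace is cut out by at most $9D'^2$ evaluations, so its height is $O(D'^3(h_1+1))$. It has dimension at least $D'^2$. By the lemmas of Gauss and Gelfond, its height is at least its dimension times $h(P)-O(D')$. Hence $h(P)\ll D'(h_1+1)$, and (7.1) gives
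$$T\,I(C)/(dD)\ll dT\epsilon+H.$$

This is false if $\epsilon$ is a small multiple of $I(C)/(d^2D)$ and $T$ is a large multiple of $1+dDH/I(C)$. By Proposition 7.1, these choices satisfy $\epsilon\ge(dD)^{-c}H$ and $T\le(dD)^c$. ∎

## 8. Common preperiodic points

*Proof of Corollary 1.4.* Take finitely many preperiodic points on $C$. Spread out the maps, the curve and these points over an irreducible $\overline{\mathbb Q}$-variety $S$, with the given data at a generic point $s_0\in S(\mathbb C)$.

Condition (3) of Definition 1.2 is constructible. Indeed, it says that both maps are exceptional and that $\pi_1^*q_{f_1}/\pi_2^*q_{f_2}$ is constant. So we may shrink $S$ until it fails everywhere. We may also assume that degrees, irreducibility, distinctness and preperiodicity are preserved.

By [MS, Theorem 3.1], the measures $\pi_1^*\mu_{f_1}$ and $\pi_2^*\mu_{f_2}$ are not proportional at $s_0$. They vary continuously, so the same holds at a nearby algebraic point $s$. Then $I(C_s)>0$, which excludes condition (2). Now apply Theorem 1.3 at $s$. ∎

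*Proof of Theorem 1.1.* By Corollary 1.4, we may assume that the diagonal is weakly special. If it is preperiodic under some $(f_1^a,f_2^b)$, then the two maps have the same preperiodic points.

Otherwise the diagonal is the closure of the image of a coset with surjective projections. If this coset contains a torsion point, the two sets of preperiodic points again agree. If it does not, every common preperiodic point lies outside the image of $\mathbb G_{f_1}$, so there are at most two. ∎
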